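\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\title{The Localization Length of Two-Dimensional\\ Random Band Matrices with Cauchy Diagonal}
\author{Claude}
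\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real symmetric matrices $H=H_0+\gamma V$ on a two-dimensional torus with $N$ sites, where $H_0$ is a band matrix and $V$ is diagonal with independent Cauchy entries. We prove that the eigenvectors are exponentially localized on a scale of at most $e^{C\sigma}$, up to a polynomial prefactor, where $\sigma$ is the classical conductivity. This is the dependence on $\sigma$ predicted by the scaling theory of localization. If $H_0$ is a random band matrix of width $W$, the bound in the bulk is $e^{CW^2}$, even for $\gamma$ as small as $W^{-1/10}$. This gives localization for $W\le c\sqrt{\log N}$, which is the conjectured threshold. For the Anderson model with Cauchy potential the bound is $e^{C/\gamma}$.
\end{abstract}

\section{Introduction}

A random band matrix describes a quantum particle on a lattice whose hopping amplitudes are random and have range $W$. On short time scales the particle diffuses. Erd\H os, Knowles, Yau and Yin \cite{EKYY} made this precise by showing that, for $\eta=\operatorname{Im}z$ not too small, local averages of $|G_{xy}(z)|^2$ follow the Green function of a random walk with steps of size $W$. The corresponding conductivity $\sigma$ is of order $W^2$. The basic question is on which length scale $\xi$, the \emph{localization length}, interference brings this diffusion to a halt.

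The scaling theory of localization \cite{AALR,GLK,LR} gives an answer in every dimension. For $d=1$ it predicts $\xi\asymp\sigma\asymp W^2$; see also \cite{FM}. For $d=2$, and in the presence of time reversal symmetry, it predicts that the conductance drops by a constant amount whenever the length scale is doubled. The conductance is therefore used up at
\begin{equation}\label{pred}
\log\xi\;\asymp\;\sigma\,.
\end{equation}
Thus two-dimensional band matrices of size $N$ should undergo a transition at $W\asymp\sqrt{\log N}$.

The one-dimensional prediction is now a theorem. Delocalization for $W\gg\sqrt N$ is due to Yau and Yin \cite{YY} and Erd\H os and Riabov \cite{ER}, and localization on the scale $W^2$ to Drogin \cite{Dro}. In two dimensions, Dubova, Yang, Yau and Yin \cite{DYYY} proved that $\xi$ exceeds every power of $W$, and Lai and Yang \cite{LY} improved this to $\xi\ge\exp(W^{1-\e})$. Both works treat complex Gaussian entries. Much less is known about upper bounds. The classical methods \cite{FS,AM} need strong disorder or extreme energies, where $\sigma$ is small. A recent preprint of OpenAI \cite{OAI} proves that the planar Anderson model with uniformly distributed potential has pure point spectrum at every disorder. As pointed out in \cite{LY}, it gives no quantitative bound on $\xi$ at weak disorder. To our knowledge the upper bound in \eqref{pred} has not been established for any model.

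In this paper we prove that upper bound for every real symmetric band matrix whose diagonal contains independent Cauchy variables. The off-diagonal entries may be arbitrary. They enter the exponent only through $\sigma$, which is the second moment of the diffusion profile at $\eta=\gamma$. The Cauchy variables are essential to our method, and we do not prove a matching lower bound.

We now describe the argument. A Cauchy potential at a site is equivalent to an absorbing lead, or \emph{port}, that has been closed by a mirror with a uniformly random phase. With some ports left open, the system has a symmetric unitary scattering matrix $S$. The numbers $P_{xy}=|S_{xy}|^2$ define a reversible random walk, as in B\"uttiker's model of dephasing \cite{But}, and $Q=\sum_{x,y}P_{xy}|x-y|^2$ measures its conductivity. Closing a port cannot increase $\E Q$. This observation, and its use along a hierarchy of sparser and sparser ports, appear in \cite{OAI}. We close the ports continuously, by a matrix diffusion, and find
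\begin{equation}\label{loss}
\frac{\dd}{\dd t}\E Q\;=\;-2\,\E\sum_a|A_{aa}|^2\,,\qquad A\;=\;SxS^*-x\,,
\end{equation}
where $x$ is the position operator. The total mass of $|A_{bc}|^2$ is $Q$. One may think of $|A_{bc}|^2$ as the law of two walkers, and then \eqref{loss} says that conductivity is lost when they meet. A box on the current length scale contains about $\sigma$ effective ports, so the walkers should meet with probability $1/\sigma$ per scale. This is \eqref{pred}.

The main new ingredient is a proof of this lower bound on the meeting probability, with no perturbative information on $S$ and no loss of powers or logarithms of $\sigma$. First, we show that \eqref{loss} controls $\sum_{b,c}|A_{bc}|^2(P^k)_{bc}$ for every fixed $k$. Second, an entropy inequality shows that at most times the walk $P$ spreads by only a bounded factor in a few further steps. Using entropy in this way is familiar from random walks in random media \cite{BDKY}. Third, we combine this with unitarity to show that $|A_{bc}|^2$ puts a fixed fraction of its mass on pairs joined by a short path of weight at least $c/\sigma$. None of the results of \cite{OAI} are used.

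\section{Formulation of the results}

\subsection{Setup}
Let $\T=(\Z/L\Z)^2$ and $N=L^2$, and write $|x-y|$ for the periodic Euclidean distance. Let $H_0$ be a deterministic real symmetric matrix indexed by $\T$, let $\gamma>0$, and set
\[
H\;=\;H_0+\gamma V\,,\qquad G(E)\;=\;(H-E)^{-1}\qquad(E\in\R)\,.
\]
Here $V$ is diagonal, and its entries are independent with density $\pi^{-1}(1+v^2)^{-1}$. Let $\Delta\ge2$ be a number such that
\begin{equation}\label{range}
(H_0)_{xy}=0\quad\text{if }|x-y|>\Delta\,,\qquad\sum_{y\ne x}|(H_0)_{xy}|\le\gamma\Delta\quad\text{for all }x\,.
\end{equation}
The diagonal of $H_0$ is arbitrary. We write $H_{0,\Lambda}$ for the restriction of $H_0$ to $\Lambda\subset\T$.

The \emph{classical conductivity} $\sigma=\sigma(E)$ is the smallest number $\sigma\ge1$ such that
\begin{equation}\label{sigma}
\gamma^2\sum_{x,y\in\Lambda}|x-y|^2\,\bigl|(H_{0,\Lambda}-E-\ii\gamma)^{-1}_{xy}\bigr|^2\;\le\;\sigma|\Lambda|
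\end{equation}
for all squares $\Lambda$ of side between $\Delta$ and $L/4$. Commuting the resolvent with the position operator gives
\begin{equation}\label{crude}
\sigma\;\le\;1+\max_\Lambda\frac1{\gamma^2|\Lambda|}\sum_{x,y\in\Lambda}|x-y|^2(H_0)_{xy}^2\;\le\;1+\Delta^4\,.
\end{equation}
The letters $C$ and $c$ denote positive constants, which are absolute unless stated otherwise.

\subsection{Localization length}

\begin{theorem}[Localization length]\label{main}
Assume \eqref{range}. For all $E\in\R$ and $x,y\in\T$ we have
\[
\E|G_{xy}(E)|^{1/4}\;\le\;C\gamma^{-1/4}e^{-|x-y|/\xi}\,,\qquad\xi\;=\;\Delta^Ce^{C\sigma(E)}\,.
\]
\end{theorem}

Let $\lambda_\alpha$ and $u_\alpha$ be the eigenvalues and normalized eigenvectors of $H$.

\begin{corollary}[Eigenvector localization]\label{evec}
Let $\mathcal I$ be a bounded interval and $\xi=\sup_{E\in\mathcal I}\Delta^Ce^{C\sigma(E)}$. Then
\begin{equation}\label{corr}
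\E\sum_{\alpha:\,\lambda_\alpha\in\mathcal I}|u_\alpha(x)|\,|u_\alpha(y)|\;\le\;C\gamma^{-1}|\mathcal I|\,e^{-|x-y|/\xi}\,.
\end{equation}
\end{corollary}

The left-hand side dominates $\E\sup_t|(e^{-\ii tH}\1_{\mathcal I}(H))_{xy}|$, so \eqref{corr} also gives dynamical localization.

\subsection{Random band matrices and the Anderson model}
Let $f$ be a smooth symmetric probability density supported in the unit disk, with $f(0)>0$. Let $s_{xy}$ be proportional to $f((x-y)/W)$, with $\sum_ys_{xy}=1$. A \emph{random band matrix} is a real symmetric matrix $H_0$ with entries $h_{xy}=s_{xy}^{1/2}\zeta_{xy}$. The $\zeta_{xy}$ are independent up to symmetry and independent of $V$. They have mean zero, variance one, and uniformly bounded moments of each order.

\begin{corollary}[Random band matrices]\label{rbm}
Fix $\kappa,\e,D>0$. Let $L$ be large, $1\le W\le\log L$, and $W^{-1/10}\le\gamma\le1$. With probability at least $1-L^{-D}$ the random band matrix $H_0$ is such that \eqref{corr} holds, with the expectation taken over $V$, for $\mathcal I=[-2+\kappa,2-\kappa]$ and
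\[
\xi\;=\;L^\e e^{CW^2}\,.
\]
Here $C$ depends on $f$, $\kappa$, and the moments. For an arbitrary bounded interval the same is true with $\xi=L^\e e^{CW^2/\gamma^2}$.
\end{corollary}

In particular, if $W\le c\sqrt{\log N}$ then with high probability all bulk eigenvectors are exponentially localized on the scale $L^{1/2}$. Note that $\gamma$ is allowed to tend to zero.

\begin{corollary}[Anderson model]\label{lloyd}
Let $H_0$ be the adjacency matrix of $\T$ and $\gamma\le1$. Then \eqref{corr} holds for every bounded interval and every $L$, with $\xi=e^{C/\gamma}$.
\end{corollary}

This is the model of Lloyd \cite{Llo}. Its mean free path is of order $1/\gamma$, so the exponent is again the predicted one.

\begin{remark}
We do not treat $\gamma=0$. Nor do we treat complex Hermitian $H_0$: for these the right-hand side of \eqref{loss} is replaced by an expression without a sign.
\end{remark}

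\section{Preliminaries}\label{sec:prelim}

Dividing $H$ by $\gamma$, we assume that $\gamma=1$ until the appendix.

\subsection{Ports}
Let $O\subset\Lambda\subset\T$. The sites of $O$ are called \emph{open}, or \emph{ports}. On $\ell^2(\Lambda)$ and $\ell^2(O)$ respectively, define
\[
G^O=\bigl(H_{0,\Lambda}+V\1_{\Lambda\setminus O}-\ii\1_O-E\bigr)^{-1},\qquad S^O=1+2\ii\,\1_OG^O\1_O\,.
\]
The inverse exists almost surely, since the determinant is a nonzero polynomial in $V$. The identity $G^O-G^{O*}=2\ii\,G^{O*}\1_OG^O$ shows that the symmetric matrix $S^O$ is unitary. In particular $\|\1_OG^O\1_O\|\le1$.

Let $O=I\sqcup J$ and $S=S^O$. The resolvent identity gives the result of \emph{closing} the ports of $I$:
\begin{equation}\label{close}
S^J\;=\;S_{JJ}+S_{JI}Z(1-S_{II}Z)^{-1}S_{IJ}\,,\qquad Z=\diag\Bigl(\frac{V_a+\ii}{V_a-\ii}\Bigr)_{a\in I}.
\end{equation}
The entries of $Z$ are independent, uniform on the unit circle, and independent of $S$.

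\subsection{The closing flow}
From here to the end of Section \ref{sec:loss}, $O=I\sqcup J$ is any finite subset of $\R^2$, and $S_0$ is any random symmetric unitary matrix indexed by $O$. We write $S_\infty$ for the right-hand side of \eqref{close} with $S=S_0$ and independent uniform phases $Z$.

Let $w_a$ be independent complex Brownian motions, with $\dd w_a\,\dd\bar w_a=\dd t$. Let $\kappa_a(t)\in\{0,1\}$ be predictable speeds. We require that $\kappa_a=0$ on $J$, and that $\kappa_a=1$ on $I$ after an almost surely finite time. With $\kappa=\diag(\kappa_a)$ and $\dd W=\diag(\kappa_a\dd w_a)$, consider
\begin{equation}\label{flow}
\dd S\;=\;S\,\dd W\,S-\dd\overline W-\tfrac12(\kappa S+S\kappa)\,\dd t\,.
\end{equation}

\begin{lemma}
The solution $S_t$ is symmetric and unitary. Its $JJ$ block converges almost surely, and given $S_0$ the limit has the law of $S_\infty$.
\end{lemma}

\begin{proof}
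Let the diagonal matrices $\alpha,\beta$ solve the Stratonovich equations $\dd\alpha=-\bar\beta\circ\dd\overline W$ and $\dd\beta=-\bar\alpha\circ\dd\overline W$, started from $(1,0)$. Then $|\alpha|^2-|\beta|^2=1$. Hence $S_t=(\alpha S_0+\beta)(\bar\beta S_0+\bar\alpha)^{-1}$ is symmetric and unitary, and It\^o's formula shows that it solves \eqref{flow}. Its $JJ$ block is \eqref{close} with $Z=-\bar\beta/\bar\alpha$.

We have $\dd Z=\bar\alpha^{-2}\dd W$ and $|\alpha|^{-2}=1-|Z|^2$. So the $Z_a$ are orthogonal bounded conformal martingales, and they converge to points of the unit circle. A product of powers of $Z_a$ or of $\bar Z_a$, with one factor for each $a$, is a martingale. Therefore the limits are independent and uniform.
\end{proof}

The matrix $P_{xy}=|S_{xy}|^2$ is symmetric and stochastic. We write $P_a$ for the probability measure $x\mapsto P_{ax}$, and $\E_a$ for the average over two independent points $x,y$ of law $P_a$. From \eqref{flow},
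\begin{equation}\label{dP}
\dd P_{xy}=\Bigl(\sum_a\kappa_aP_{xa}P_{ay}-(\kappa_x+\kappa_y)P_{xy}+\kappa_x\delta_{xy}\Bigr)\dd t+2\re\sum_a\kappa_a\,p^a_{xy}\,\dd w_a\,,
\end{equation}
where $p^a_{xy}=\bar S_{xy}S_{xa}S_{ay}-\delta_{xa}\delta_{ya}S_{aa}$. Consequently, if $\Phi$ is symmetric and vanishes on the diagonal, then
\begin{equation}\label{drift}
\text{the drift of }\sum_{x,y}P_{xy}\Phi_{xy}\quad\text{is}\quad\sum_a\kappa_a\,\E_a[\Phi_{xy}-\Phi_{xa}-\Phi_{ay}]\,.
\end{equation}

For a function $f$ on $O$ with values in a Euclidean space, define
\[
D_a(f)=\E_a[f(x)-f(a)]\,,\qquad\Gamma_a(f)=\E_a|f(x)-f(a)|^2\,,\qquad Q(f)=\sum_a\Gamma_a(f)\,.
\]
We call $Q(f)$ the \emph{energy} of $f$, and omit $f$ when $f(x)=x$. The energy of a set of edges $(x,y)$ is the sum of $P_{xy}|x-y|^2$ over that set. We shall often use the stereographic projection $f_{z,R}:\R^2\to\mathbb S^2$, which satisfies
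\begin{equation}\label{stereo}
|f_{z,R}(x)-f_{z,R}(y)|=\frac{2|x-y|}{R\langle x\rangle\langle y\rangle}\,,\qquad\langle x\rangle=\Bigl(1+\frac{|x-z|^2}{R^2}\Bigr)^{1/2}.
\end{equation}

\begin{lemma}\label{energy}
\begin{enumerate}
\item[(i)] The drift of $Q_t(f)$ is $-2\sum_a\kappa_a|D_a(f)|^2$. Its bracket grows at a rate of at most $8\sum_a\kappa_a\Gamma_a(f)^2$. In particular $\E Q_\infty(f)\le\E Q_t(f)\le\E Q_0(f)$.
\item[(ii)] If $|f|=1$, then
\[
\E\int_0^\infty\sum_a\kappa_a\Gamma_a(f)^2\,\dd t\le2\,\E Q_0(f)\,,\qquad\E\int_0^\infty Q_t(f)\sum_a\kappa_a\Gamma_a(f)^2\,\dd t\le\E Q_0(f)^2+16\,\E Q_0(f)\,.
\]
\item[(iii)] If $O$ lies in a square of side $n$, then $Q_t\le Q_0+\mathcal M_t$ for a martingale $\mathcal M$ with $\E\mathcal M_\infty^2\le Cn^2\,\E Q_0$.
\item[(iv)] Let $q_a=1-P_{aa}$. Then $q_a^{1/4}+\frac3{16}\int_0^t\kappa_aq_a^{1/4}\dd s$ is a supermartingale.
\end{enumerate}
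\end{lemma}

\begin{proof}
The drift in (i) is given by \eqref{drift}. To compute the coefficient of $\dd w_a$ we may assume that $f(a)=0$. Since $\sum_y\bar S_{xy}S_{ay}=\delta_{xa}$, we get
\[
\sum_{x,y}p^a_{xy}|f(x)-f(y)|^2=-2\sum_{x,y}S_{xa}f(x)\cdot\bar S_{xy}\,S_{ya}f(y)\,.
\]
This is at most $2\Gamma_a(f)$ in modulus, because $\|S\|=1$.

If $|f|=1$ then $\Gamma_a(f)=-2f(a)\cdot D_a(f)\le2|D_a(f)|$. Part (ii) now follows from It\^o's formula for $Q_t(f)$ and $Q_t(f)^2$. For (iii), apply (ii) to $f_{z,n}$ with $z$ in the square, noting that $n^2\Gamma_a(f_{z,n})\asymp\Gamma_a$.

By \eqref{dP}, the drift of $q_a$ is at most $-\kappa_aq_a^2$, and its bracket grows at a rate of at least $2\kappa_aq_a^2(1-q_a)$. Apply It\^o's formula to $(q_a+\delta)^{1/4}$ and let $\delta\to0$ to obtain (iv).
\end{proof}

\section{Collision estimates}\label{sec:coll}

In this section $\kappa=1$ on $I$. For $j=1,2$ let $F_j=\diag(x_j)$, and define
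\[
A^j=SF_jS^*-F_j\,,\qquad B_{bc}=\sum_j|A^j_{bc}|^2\,.
\]
The matrices $A^j$ are Hermitian, and
\begin{equation}\label{Aid}
B_{aa}=|D_a|^2\,,\qquad(S^*A^j)_{ab}=\bar S_{ab}(a_j-b_j)\,,\qquad\sum_cB_{cb}=\Gamma_b\,.
\end{equation}
Let $P_I$ and $B_I$ be the restrictions to $I\times I$, and set $\cN_k=\tr(B_IP_I^k)\ge0$. The rate at which energy is lost is $2\cN_0$. It controls all the other $\cN_k$.

\begin{proposition}\label{chain}
For every $k\ge0$ we have $\int_0^\infty\E\cN_k\,\dd t\le C_k\,\E Q_0$.
\end{proposition}

\begin{proof}
For $k=0$ this is Lemma \ref{energy}(i). By induction it suffices to show that
\begin{equation}\label{chain1}
\text{the drift of }\cN_k\text{ is at least }2\cN_{k+1}-C_k(\cN_0+\dots+\cN_k)\,.
\end{equation}
Indeed, we may then integrate up to times tending to infinity along which $\E\cN_k\to0$. We treat the two coordinates separately and drop the index $j$. From \eqref{flow},
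\[
\dd A=S\,\dd W A+A\,\dd\overline WS^*+\bigl(S\kappa\hat DS^*-\tfrac12(\kappa A+A\kappa)\bigr)\dd t\,,\qquad\hat D=\diag(A_{aa})\,.
\]
For the rest of the proof all matrices are restricted to $I\times I$. Thus $\|S\|\le1$, and the powers of $P$ have entries and row sums at most one. We find
\[
\dd B_{bc}=\bigl((PB+BP-2B)_{bc}+2\re\bar A_{bc}(S\hat DS^*)_{bc}\bigr)\dd t+2\re\sum_a(\beta^a_{bc}+\beta^a_{cb})\,\dd w_a\,,
\]
where $\beta^a_{bc}=\bar A_{bc}S_{ba}A_{ac}$.

The drift of $B$ contributes at least $2\cN_{k+1}-2\cN_k-2(\cN_k\cN_0)^{1/2}$, by Cauchy--Schwarz. The drift of $P$ is $(1-P)^2$, and it contributes at least $-2k\cN_k$. It remains to bound the covariations between two different factors of $BP^k$.

Consider first two factors of $P$. Their covariation is twice the real part of $\sum_a\tr(p^aR\,\bar p^aR')$, where $R=P^i$ and $R'=P^jBP^l$ with $i+j+l=k-2$. Without the diagonal parts of $p^a$, this sum is
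\[
\sum_{x,y,y'}\bar S_{xy}R'_{y'x}\sum_{a,x'}u_a\bar S_{ax'}v_{x'}\,,\qquad u_a=S_{xa}S_{ay}\bar S_{ay'}\,,\quad v_{x'}=R_{yx'}S_{x'y'}\,.
\]
The inner sum is at most $\|u\|\|v\|$. By Cauchy--Schwarz the total is at most
\[
\Bigl(\sum_{x,y,y'}R'_{y'x}\|u\|^2\Bigr)^{1/2}\Bigl(\sum_{x,y,y'}R'_{y'x}P_{xy}\|v\|^2\Bigr)^{1/2}\le(\cN_{j+l+2}\,\cN_k)^{1/2}\,.
\]
Here we used $\sum_yP_{ay}\le1$ in the first factor and $R_{yx'}^2\le R_{yx'}$ in the second. A term with one diagonal part is bounded by
\[
\sum_{a,x,y}|S_{xy}||S_{xa}||S_{ay}|R_{ya}R'_{ax}\le(\cN_{k-1}\,\cN_{j+l+1})^{1/2}\,.
\]
The term with two diagonal parts is bounded by $\sum_aR_{aa}R'_{aa}\le\cN_{j+l}$.

Next, consider $B$ and one factor of $P$. Up to transposition we have to bound $\sum_a\tr(\beta^aR\,\bar p^aR')$, where $R=P^i$ and $R'=P^j$ with $i+j=k-1$. The main part is
\[
\sum_{c,x,y}R_{cx}S_{xy}\sum_{a,b}u_aS_{ab}v_b\,,\qquad u_a=A_{ac}\bar S_{xa}\bar S_{ay}\,,\quad v_b=\bar A_{bc}R'_{yb}\,.
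\]
The same argument bounds it by $(\cN_{i+1}\cN_k)^{1/2}$. The diagonal part is bounded by
\[
\sum_{a,b,c}|A_{bc}||S_{ba}||A_{ac}|R_{ca}R'_{ab}\le(\cN_{k-1}\,\cN_i)^{1/2}\,.
\]
All indices that occurred are at most $k$, which proves \eqref{chain1}.
\end{proof}

\section{Loss of conductivity}\label{sec:loss}

This section contains the core of the proof. It shows that a range of $O(\sigma)$ dyadic scales reduces the conductivity by any prescribed factor.

\begin{proposition}\label{core}
For every $\e\in(0,1)$ there is a constant $C_\e$ with the following property. Let $\sigma\ge1$, and let $n$ be an integer with $\log n\ge C_\e\sigma$. Suppose that $O\subset[0,n)^2$ and that $J$ lies within distance $1$ of the boundary of this square. Suppose that initially, for each of the $n^2$ unit cells $i$,
\begin{equation}\label{hyp}
Y_i=\sum_{x\in i}\sum_yP_{xy}\bigl(|x-y|^2+|x-y|^4\bigr)\qquad\text{satisfies}\qquad\E Y_i^2\le\sigma^2\,.
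\end{equation}
Then $\E Q_\infty\le\e\sigma n^2$.
\end{proposition}

We assume that $\sigma\le\log n$ and $\E Q_\infty>\e\sigma n^2$, and shall prove that $\log n\le C\sigma$. In this section constants may depend on $\e$, and $o(1)$ refers to $n\to\infty$, uniformly in everything else. We abbreviate
\[
\cQ=\sigma n^2\log n\,,\qquad T=200\log n\,,\qquad\ell=n^{3/4}\,,\qquad R_a=\Gamma_a^{1/2}\,.
\]
Let $\mathcal B$ be the set of points within distance $\ell$ of the boundary. By \eqref{hyp} and Lemma \ref{energy}, at every stopping time we have
\begin{equation}\label{apriori}
\E Q\le\sigma n^2\,,\qquad\E Q^2\le C\sigma^2n^4\,.
\end{equation}

\subsection{Thinning}
The number of ports is not bounded in terms of $n$. We first reduce their effective number $\Psi=\sum_{a\in I}q_a^{1/4}$ without creating long edges.

\begin{lemma}\label{thin}
There are speeds and an almost surely finite stopping time at which
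\[
\E\Psi^{1/2}\le Cn^6\,,\qquad\E\sum_{x,y}P_{xy}|x-y|^2\log_+|x-y|=o(\cQ)\,.
\]
\end{lemma}

\begin{proof}
We proceed in steps of unit duration, and stop at the first integer time with $\Psi\le1+Q^4$. The first bound will then follow from \eqref{apriori}. The ports $a\in I$ with $\Gamma_a\le2q_a^{1/4}Q/\Psi$ account for at least half of $\Psi$. In each step we choose the one with the largest $q_a$ and run only this port.

During the step we have $\dd S_{ax}=S_{ax}(S_{aa}\dd w_a-\dd t/2)$ for $x\ne a$. Hence the conditional expectation of $\int\Gamma_a^2\,\dd t$ over the step is at most $C\Gamma_a^2\le Cq_a^{1/4}\Psi^{-3/2}$, evaluated at its beginning. By Lemma \ref{energy}(iv), the conditional expectation of $\Psi$ drops by at least $cq_a^{1/4}$. By concavity, that of $-(1+\Psi)^{-1/2}$ drops by at least $cq_a^{1/4}\Psi^{-3/2}$. Since this function is bounded, the sum of $q_a^{1/4}\Psi^{-3/2}$ over all steps has expectation at most $C$. Each term is at least $|I|^{-3/2}/2$, so the procedure terminates. Moreover, over its whole duration,
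\begin{equation}\label{cost}
\E\int\sum_a\kappa_a\Gamma_a^2\,\dd t\le C\,.
\end{equation}

Let $\rho=\log n$ and $\mathcal T=\sum_j\bigl(Q(x_j)-\rho^2Q(e^{\ii x_j/\rho})\bigr)$. Initially $\E\mathcal T\le C\sigma n^2/\rho^2$, by \eqref{hyp}. We have $\rho|D_a(e^{\ii x_j/\rho})|\le|D_a(x_j)|+\Gamma_a/\rho$. Hence the drift of $\mathcal T$ is at most $C\rho^{-1}\sum_a\kappa_a(|D_a|^2+\Gamma_a^2)$. By \eqref{cost} and Lemma \ref{energy}(i), at the end $\E\mathcal T\le C\sigma n^2/\rho$. The edges longer than $5\rho$ have energy at most $4\mathcal T$. So the sum in the statement has expectation at most $C\sigma n^2\log\rho$.
\end{proof}

We now reset the clock, so that $t=0$ is the stopping time of Lemma \ref{thin}. From then on $\kappa=1$ on $I$. Lemma \ref{energy}(iv) gives $\E\Psi_t^{1/2}\le Cn^6e^{-3t/32}$.

\begin{lemma}\label{negl}
Each of the following sets of edges has expected energy $o(\sigma n^2)$:
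\begin{enumerate}
\item[(i)] at any time, the edges of length at most $\ell$ with an endpoint in $\mathcal B$;
\item[(ii)] at any time, the edges with both endpoints in $I$ and $P_{xy}\le n^{-100}$;
\item[(iii)] at time $T$, the edges with an endpoint in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be $\ell^{-1}$-Lipschitz, equal to one within distance $2\ell$ of the boundary and to zero beyond distance $3\ell$. The energy in (i) is at most $CQ(f)$ with $f=\ell\chi\cdot(e^{\ii x_1/\ell},e^{\ii x_2/\ell})$. By \eqref{hyp} and Lemma \ref{energy}(i), $\E Q(f)\le C\sigma n\ell$.

Since $P_{xy}\le(q_xq_y)^{1/2}$ for $x\ne y$, the energy in (ii) is at most
\[
\min(Q,2n^{-48}\Psi^2)\le Cn^{-6}Q^{7/8}\Psi^{1/4}\,.
\]
The energy in (iii) is at most $\min(Q,4n^2\Psi)\le Cn^{1/2}Q^{3/4}\Psi^{1/4}$. In both cases Cauchy--Schwarz and \eqref{apriori} bound the expectation by $C$.
\end{proof}

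\subsection{Regular ports}
Fix $\zeta>0$ and set $U_a=\{x:\zeta R_a\le|x-a|\le R_a/\zeta\}$. A port $a\in I\setminus\mathcal B$ is \emph{regular} if $\zeta\le R_a\le\sqrt n/\zeta$ and
\begin{equation}\label{reg}
P_a\{x\in U_a:|x-z|\ge\zeta R_a\}\ge\zeta\qquad\text{for all }z\in\R^2\,.
\end{equation}
So a regular port has a fixed probability of jumping by its root mean square distance, and these jumps do not all go to one place. The next lemma says that energy cannot be carried to large scales without passing through regular ports.

\begin{lemma}\label{regular}
There are $\zeta,c_1>0$, depending only on $\e$, such that for large $n$
\[
\E\int_0^T\sum_{a\text{ regular}}\Gamma_a\,\dd t\ge c_1\cQ\,.
\]
\end{lemma}

\begin{proof}
Let $g_*=\frac12\log n$, $g(X)=\min(\log_+|X|,g_*)$, and $\Phi(X)=|X|^2g(X)$. Set $\mathcal L=\sum_{x,y}P_{xy}\Phi(x-y)$. By Lemma \ref{thin}, $\E\mathcal L_0=o(\cQ)$. By Lemma \ref{negl}(i),(iii), the edges shorter than $\sqrt n$ have negligible energy at time $T$. Since $\E Q_T\ge\E Q_\infty$, we get $\E\mathcal L_T\ge(\e/2-o(1))\cQ$.

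We estimate the drift using \eqref{drift}. Write $X=x-a$, $Y=y-a$, and
\[
\Xi=|X||Y|\Bigl(\1\bigl(\tfrac12\le|X|\vee|Y|\le\sqrt n\bigr)+|g(X)-g(Y)|\Bigr)\,.
\]
If $|Y|\le|X|$ then $g(X-Y)\le g(X)+\1(\frac12\le|X|\le\sqrt n)|Y|/|X|$. Hence, for all $X$ and $Y$,
\[
\Phi(X-Y)-\Phi(X)-\Phi(Y)\le4\Xi-2\,X\cdot Y\,\bigl(g(X)\vee g(Y)\bigr)\,.
\]
Let $D^-_s=\E_a[X;g(X)\le s]$ and $D^+_s=D_a-D_s^-$. Then $|D^-_s|\le|D_a|+(|D_s^-||D_s^+|)^{1/2}$. For $\delta\in(0,1)$ we therefore have
\[
-\E_a\bigl[X\cdot Y\,(g(X)\vee g(Y))\bigr]=\int_0^{g_*}\bigl(|D_s^-|^2-|D_a|^2\bigr)\dd s\le\delta g_*|D_a|^2+\delta^{-1}\E_a\Xi\,.
\]
Take $\delta=\e/4$. By Lemma \ref{energy}(i), the terms $|D_a|^2$ contribute at most $\e\cQ/8$ to $\E\mathcal L_T-\E\mathcal L_0$. We conclude that
\begin{equation}\label{Xi}
\E\int_0^T\sum_{a\in I}\E_a\Xi\,\dd t\ge c\,\cQ\,.
\end{equation}

Next,
\[
\E_a\Xi\le C\,\E_a\bigl[|X|^{3/2};|X|\ge\tfrac12\bigr]\,\E_a\bigl[|Y|^{1/2};|Y|\le\sqrt n\bigr]\le C\Gamma_a\,.
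\]
By H\"older's inequality, the bound improves to $C\eta^{1/2}\Gamma_a$ unless
\begin{equation}\label{prereg}
\eta\le R_a\le\sqrt n/\eta\qquad\text{and}\qquad P_a(|X|\ge\eta R_a)\ge\eta\,.
\end{equation}
Fix $\eta$ small. By \eqref{Xi} and \eqref{apriori}, the ports satisfying \eqref{prereg} have expected time-integrated energy at least $c\cQ$. We discard those with $|D_a|>\eta^2R_a/10$. This costs $O(\sigma n^2)=o(\cQ)$, by Lemma \ref{energy}(i).

The remaining ports satisfy \eqref{reg} with $\zeta=\eta^4/400$. Indeed, suppose that \eqref{reg} fails at $z$. Then all but $2\zeta$ of the mass of $P_a$ lies within distance $\zeta R_a$ of $a$ or of $z$. By \eqref{prereg}, the ball around $z$ has mass at least $\eta/2$, and $|z-a|\ge\eta R_a/2$. Thus $|D_a|\ge(\eta^2/4-2\sqrt\zeta)R_a>\eta^2R_a/10$, a contradiction.

Finally, for such a port $\Gamma_a$ is at most $\zeta^{-3}$ times the energy of the edges from $a$ to $U_a$. By Lemma \ref{negl}(i) we may therefore discard the ports in $\mathcal B$.
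\end{proof}

For a regular port $b$, let $R$ be the power of two with $R\le R_b<2R$. Let $z$ be a point of $R\Z^2$ nearest to $b$, and set $f_b=f_{z,R}$. The following bound is the only place where we use that the dimension is two.

\begin{lemma}\label{local}
We have $\E\int_0^T\sum_{b\text{ regular}}\Gamma_b\,Q(f_b)\,\dd t\le C\sigma\cQ$.
\end{lemma}

\begin{proof}
Fix $z$ and $R\ge\zeta/2$, and let $f=f_{z,R}$. By \eqref{stereo},
\[
|f(x)-f(y)|^2\le CR^{-2}\langle x\rangle^{-4}\bigl(|x-y|^2+|x-y|^4\bigr)\,.
\]
Hence \eqref{hyp} shows that the energy of $f$ before thinning has second moment at most $C\sigma^2$. If $f_b=f$ then $\Gamma_b(f)\ge c$ by \eqref{reg}, so that $\Gamma_b\le CR^2\Gamma_b(f)^2$. By Lemma \ref{energy}(ii), these ports contribute at most $CR^2\sigma^2$. There are $O(n^2/R^2)$ values of $z$ and $O(\log n)$ values of $R$.
\end{proof}

\subsection{The entropy inequality}
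For a function $h(x,a)$ of an oriented edge, which may be random and depend on time, define
\[
\langle h\rangle_\rho=\frac1\cQ\,\E\int_0^T\sum_{a\in I}\ \sum_{x:\,|x-a|\le\rho}P_{xa}|x-a|^2\,h(x,a)\,\dd t\,.
\]
By \eqref{apriori}, $\langle1\rangle_\rho\le200$. Let $\Pi_{xy}=\sum_{a\in I}P_{xa}P_{ay}$, and set
\[
\pi_M(x,a)=P_a\bigl\{y:\ |y-x|\ge\tfrac12|x-a|,\ \Pi_{xy}<P_{xa}/M\bigr\}\,.
\]

\begin{lemma}\label{entropy}
For fixed $M\ge4$ we have $\langle\pi_M\rangle_\ell\le C/\log M+o(1)$.
\end{lemma}

\begin{proof}
Let $\lambda(p)=\log(1+n^{101}p)$ and $\varphi(p)=\int_0^p\lambda$. Define $\mathcal S=\sum_{x,y}|x-y|^2\varphi(P_{xy})$, so that $0\le\mathcal S\le CQ\log n$. For $x\ne y$ the bracket of $P_{xy}$ grows at the rate $2P_{xy}\Pi_{xy}$, and $p\varphi''(p)\le1$.

Write $X=x-a$, $Y=y-a$, $\lambda_x=\lambda(P_{xa})$, $\lambda_y=\lambda(P_{ay})$, and $\lambda_*=\lambda_x\wedge\lambda_y$. By \eqref{dP}, the drift of $\mathcal S$ is at most
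\[
\sum_{a\in I}\E_a\bigl[|x-y|^2(\lambda(P_{xy})+1)-|X|^2\lambda_x-|Y|^2\lambda_y\bigr]\,.
\]
Since $\E_a[X\cdot Y\lambda_*]=\int_0^\infty|\E_a[X;\lambda_x>s]|^2\dd s\ge0$, this is at most
\[
\sum_{a\in I}\E_a\bigl[|x-y|^2(\lambda(P_{xy})-\lambda_*+1)-2|X|^2(\lambda_x-\lambda_*)\bigr]\,.
\]

We insert $\lambda(\Pi_{xy})$ between $\lambda(P_{xy})$ and $\lambda_*$. From $\lambda(p)-\lambda(p')\le p/p'$ we get
\[
\Pi_{xy}\bigl(\lambda(P_{xy})-\lambda(\Pi_{xy})\bigr)\le P_{xy}
\]
and
\[
\sum_{a\in I}P_{xa}P_{ay}\bigl(\lambda(\Pi_{xy})-\lambda_*\bigr)_+\le\Pi_{xy}\sum_a(P_{xa}\vee P_{ay})\le2\Pi_{xy}\,.
\]
Moreover $\sum_{x,y}\Pi_{xy}|x-y|^2\le2Q$. Hence the drift is at most
\[
7Q-\sum_{a\in I}\E_a\bigl[|x-y|^2(\lambda_*-\lambda(\Pi_{xy}))_++2|X|^2(\lambda_x-\lambda_*)\bigr]\,.
\]
Integrating over $[0,T]$ gives
\[
\E\int_0^T\sum_{a\in I}\E_a\bigl[|X|^2(\lambda_x-\lambda(\Pi_{xy}))_+\,;\,|x-y|\ge\tfrac12|X|\bigr]\dd t\le C\cQ\,.
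\]
By Lemma \ref{negl}(i),(ii), we may disregard the edges $(x,a)$ of length at most $\ell$ with $P_{xa}\le n^{-100}$. For the others, and for large $n$, the inequality $\Pi_{xy}<P_{xa}/M$ implies $\lambda_x-\lambda(\Pi_{xy})\ge\log(M/2)$.
\end{proof}

Lemma \ref{entropy} says nothing about paths that return close to their starting point. These are handled by two further steps. Let
\[
K=P_I^2+P_I^4\,,
\]
extended by zero outside $I\times I$. Its row sums are at most $2$, and the triangle inequality gives
\begin{equation}\label{Kenergy}
\sum_{x,y}K_{xy}|f(x)-f(y)|^2\le20\,Q(f)\,.
\end{equation}
Define $\beta_M(x,a)=P_a\{y:K_{xy}<P_{xa}/M\}$.

\begin{lemma}\label{tight}
For every $\delta>0$ there is an $M$ such that $\langle\beta_M\rangle_{n^{2/3}}\le\delta$ for large $n$.
\end{lemma}

\begin{proof}
It suffices to obtain the bound $C\delta$ for small $\delta$. Write $r=|x-a|$. We discard the edges with an endpoint in $\mathcal B$, those with $r\le\delta R_a$, and those with $|D_a|>\delta^2R_a/4$. By Lemmas \ref{negl}(i) and \ref{energy}(i), this costs $C\delta^2+o(1)$. For the remaining edges $R_a\le n^{2/3}/\delta$. So, up to $P_a$-probability $o(1)$, the point $y$ is within distance $\ell/2$ of $a$, and then it belongs to $I$.

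The points $y$ with $|y-x|\ge r/2$ are covered by Lemma \ref{entropy}. Let $\mathcal U$ be the ball $|y-x|<r/2$. The edges with $P_a(\mathcal U)\le\delta$ cost at most $C\delta$, so assume that $P_a(\mathcal U)>\delta$.

Let $v=(x-a)/r$. Under $P_a$, the positive part of $(y-a)\cdot v$ has mean at least $\delta r/2$. Since $|D_a|\le\delta r/4$, its negative part has mean at least $\delta r/4$. By Cauchy--Schwarz, the set
\[
\mathcal U'=\{x':(x'-a)\cdot v\le-\delta r/8,\ |x'-a|\le\ell/2\}\subset I
\]
therefore satisfies $P_a(\mathcal U')\ge\delta^4/100$. For $x'\in\mathcal U'$ and $y\in\mathcal U$, the angle at $a$ between $x'$ and $y$ is at least $60^\circ$. Hence
\[
|x'-x|\ge r\,,\qquad|x'-y|\ge\tfrac12|x'-a|\,,\qquad r\le8|x'-a|/\delta\,.
\]
Let
\[
\phi(x,a,y)=P_a\{x'\in\mathcal U':\Pi_{xx'}<P_{xa}/M\text{ or }\Pi_{x'y}<P_{x'a}/M\}\,.
\]
The three inequalities above show that the average of $\sum_{y\in\mathcal U}P_{ay}\phi(x,a,y)$ over our edges is at most $(1+64/\delta^2)\langle\pi_M\rangle_\ell$. By Lemma \ref{entropy} we may choose $M$ so that the triples with $\phi>\delta^4/200$ cost at most $\delta$. For all other triples with $y\in I$,
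\[
(P_I^4)_{xy}\ge\sum_{x'\in\mathcal U'}\Pi_{xx'}\Pi_{x'y}\ge\frac{\delta^4}{200M^2}\,P_{xa}\,.
\]
This is the claim, with a larger $M$.
\end{proof}

\subsection{Proof of Proposition \ref{core}}
We shall choose constants in the order $M$, $\delta_1$, $M'$, and we set $\delta=\zeta\delta_1/12$. For a regular port $b$ let $U_b'=\{x\in U_b:\beta_M(x,b)\le\zeta/16\}$. Call $b$ \emph{good} if
\begin{equation}\label{good}
P_b(U_b\setminus U_b')\le\frac\zeta{16}\,,\qquad Q(f_b)\le M\sigma\,,\qquad\sum_{a\in U_b}P_{ba}\,\beta_{M'}(b,a)\le\delta\,.
\end{equation}
For large $n$, every $x\in U_b$ lies in $I$ and satisfies $|x-b|\le n^{2/3}$ and $\Gamma_b\le|x-b|^2/\zeta^2$. We apply Markov's inequality together with Lemmas \ref{regular}, \ref{local}, and \ref{tight}. This allows us to fix $M$, and then for any $\delta_1$ to choose $M'$, such that
\begin{equation}\label{goodmass}
\E\int_0^T\sum_{b\text{ good}}\Gamma_b\,\dd t\ge\frac{c_1}2\,\cQ\,.
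\end{equation}
The next three steps are deterministic and take place at a fixed time. In them, $C$ and $c$ depend on $\zeta$ and $M$, but not on $\delta_1$ or $M'$.

\medskip\noindent\emph{Step 1. The level of a good port.}
Let $b$ be good, and let $\theta$ be the smallest power of two that is at least $\max_{x\in U_b'}P_{bx}$. Apply the definition of $U_b'$ to a maximizer. It shows that all but $\zeta/16$ of the mass of $P_b$ sits on at most $4M/\theta$ points. With $M_0=64M/\zeta$ we deduce that $P_b\{y:P_{by}<\theta/M_0\}\le\zeta/8$. Hence the set
\[
U_b''=\{x\in U_b':P_{bx}\ge\theta/M_0\}
\]
satisfies $P_b(U_b\setminus U_b'')\le3\zeta/16$. Put $M_1=M_0M$. For $x\in U_b''$, the definition of $U_b'$ and \eqref{reg} show that
\begin{equation}\label{Ubx}
U_{b,x}=\{a\in U_b'':K_{xa}\ge\theta/M_1,\ |a-x|\ge\zeta R_b\}\qquad\text{satisfies}\qquad P_b(U_{b,x})\ge\zeta/2\,.
\end{equation}
In particular $U_b''$ and $U_{b,x}$ each have at least $\zeta/(2\theta)$ elements. For $a\in U_{b,x}$ we have $|f_b(a)-f_b(x)|\ge c$ by \eqref{stereo}. Summing over $x$ and $a$ in \eqref{Kenergy} gives $c/\theta\le Q(f_b)$. By \eqref{good},
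\begin{equation}\label{level}
\theta\ge c/\sigma\,.
\end{equation}

\medskip\noindent\emph{Step 2. A common target set.}
Put $M_2=M_0M_1M'/\delta$, and define
\begin{align*}
\Omega(x,\theta)&=\{y\in I:(KP_I)_{xy}\ge\theta/M_2\}\,,\\
\mathcal A(x,\theta)&=\{a:K_{xa}\ge\theta/M_1,\ P_a(\Omega(x,\theta)^c)\le\delta_1\}\,.
\end{align*}
These sets do not depend on $b$, and $|\mathcal A(x,\theta)|\le2M_1/\theta$. We claim that if $b$ is good, has level $\theta$, and $x\in U_b''$, then
\begin{equation}\label{target}
P_b\bigl(U_{b,x}\cap\mathcal A(x,\theta)\bigr)\ge\zeta/4\,.
\end{equation}
Let $\nu$ be the restriction of $P_b$ to $U_{b,x}$, so that $\nu_a\le M_1K_{xa}$. Under the measure $\nu P$, the points $y$ with $(\nu P)_y<\delta K_{by}$ have mass at most $2\delta$. By \eqref{good}, those with $K_{by}<\theta/(M_0M')$ have mass at most $\delta$. Every other point lies in $I$ and satisfies $(KP_I)_{xy}\ge(\nu P)_y/M_1\ge\theta/M_2$. Thus $\sum_a\nu_aP_a(\Omega(x,\theta)^c)\le3\delta$. Now \eqref{target} follows from \eqref{Ubx} and Markov's inequality.

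\medskip\noindent\emph{Step 3. Lower bound on $B$.}
For $x\in I$ and powers of two $R$ and $\theta$, let $\cG=\cG(x,R,\theta)$ be the set of good ports $b$ of level $\theta$ with $R\le R_b<2R$ and $x\in U_b''$. Write $\Omega=\Omega(x,\theta)$ and $\mathcal A=\mathcal A(x,\theta)$.

Let $f$ be the nearest point projection onto the ball of radius $4R/\zeta$ around $x$. Then $f$ is $1$-Lipschitz and $(f(a)-f(b))\cdot(a-b)\ge0$. It is the identity on $\cG$ and on $U_b$ for $b\in\cG$. Define
\[
\mathcal X^j=S\,\1_{\mathcal A}\,[S,f_j]^*\,\1_\cG\,.
\]
In what follows, norms and inner products are Hilbert--Schmidt and are summed over $j$. By \eqref{Aid} and \eqref{target},
\[
\langle\mathcal X,A\1_\cG\rangle=\sum_{b\in\cG}\sum_{a\in\mathcal A}P_{ab}\,(f(a)-f(b))\cdot(a-b)\ge cR^2|\cG|\,.
\]
Both $\|\mathcal X\|^2$ and $\|A\1_\cG\|^2$ are at most $\sum_{b\in\cG}\Gamma_b\le4R^2|\cG|$. The operator norm of $[S,f_j]$ is at most $8R/\zeta$. Therefore
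\[
\|\1_{\Omega^c}\mathcal X\|^2\le CR^2\sum_{a\in\mathcal A}P_a(\Omega^c)\le C\delta_1R^2/\theta\,.
\]
Splitting the inner product into the rows in $\Omega$ and in $\Omega^c$, we obtain
\begin{equation}\label{group}
\theta\sum_{b\in\cG}\sum_{y\in\Omega}B_{yb}=\theta\|\1_\Omega A\1_\cG\|^2\ge c\,\theta R^2|\cG|-C\delta_1R^2\,.
\end{equation}

We sum \eqref{group} over the triples $(x,R,\theta)$ with $\cG\ne\emptyset$. Since $\theta|U_b''|\ge\zeta/2$, the first term on the right gives at least $c\sum_{b\text{ good}}\Gamma_b$. For the second term, \eqref{Ubx} shows that each such triple satisfies
\[
R^2\le C\sum_a\theta R^2\,\1(\theta\le M_1K_{xa})\,\1(\zeta R\le|x-a|)\,.
\]
The sums over $\theta$ and $R$ are geometric, so by \eqref{Kenergy} the total is at most $CQ$. On the left of \eqref{group} we use $\theta\le M_0P_{bx}$. We also use $1\le CM_2\sigma(KP_I)_{xy}$ for $y\in\Omega$, which follows from \eqref{level}. Each good $b$ has only one pair $(R,\theta)$, and $\tr(B_IP_IKP_I)=\cN_4+\cN_6$. We arrive at
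\[
CM_2\,\sigma\,(\cN_4+\cN_6)\ge c\sum_{b\text{ good}}\Gamma_b-C\delta_1Q\,.
\]

\medskip\noindent\emph{Conclusion.}
Integrate the last inequality over $[0,T]$ and take expectations. By \eqref{goodmass} and \eqref{apriori}, we may fix $\delta_1$ so small that the right-hand side is at least $c\cQ$. This fixes $M'$ and $M_2$. Proposition \ref{chain} now gives
\[
c\,\sigma n^2\log n\le C\sigma\int_0^T\E(\cN_4+\cN_6)\,\dd t\le C\sigma^2n^2\,.
\]
Hence $\log n\le C\sigma$, which proves Proposition \ref{core}.\qed

\section{Localization bounds}

We return to the matrix $H$, and write $\sigma=\sigma(E)$. We first iterate Proposition \ref{core} until the conductance is small, and then deduce exponential decay.

\subsection{Absorbing walls}
Let $K_0$ be a large absolute constant, to be chosen below. Set
\[
w=\lceil\Delta\rceil^{K_0}\,,\qquad r_{\max}=w^4e^{K_0\sigma}\,.
\]

Suppose that a set $Y$ has a $w/4$-neighbourhood $Y'$ consisting of open sites, and that $\psi=G^O\phi$ with $\phi=0$ on $Y'$. Let $Y_j$ be the $j\Delta$-neighbourhood of $Y$. Pairing the equation for $\psi$ with $\1_{Y_j}\psi$ and taking imaginary parts gives
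\[
\|\psi\|_{Y_j}^2\le\Delta\|\psi\|_{Y_j}\|\psi\|_{Y_{j+1}\setminus Y_j}\,.
\]
Hence $\|\psi\|^2_{Y_{j+1}}\ge(1+\Delta^{-2})\|\psi\|^2_{Y_j}$. Iterating, we get
\begin{equation}\label{wall}
\|\psi\|_Y\le\varkappa\|\psi\|_{Y'}\,,\qquad\varkappa=e^{-cw/\Delta^3}\le r_{\max}^{-100}\,.
\end{equation}
The last inequality holds for large $K_0$, by \eqref{crude}.

Now cut the domain into pieces. Let $\Theta$ be the part of $H_0$ that joins different pieces, and let $G^\oplus$ and $P^\oplus$ refer to the system with $\Theta$ removed. Suppose that $\Theta$ is supported on at most $Cr_{\max}^2$ sites, and that their $w/2$-neighbourhood is open. Then
\begin{equation}\label{cut}
\sum_{x,y\in O:\,|x-y|\ge w}\bigl(P_{xy}-2P^\oplus_{xy}\bigr)_+\le r_{\max}^{-100}\,.
\end{equation}
To see this, write $G^O_{xy}-G^\oplus_{xy}=-\sum_{z,z'}G^\oplus_{xz}\Theta_{zz'}G^O_{z'y}$. In each term $|x-z|>w/3$ or $|y-z'|>w/3$. By \eqref{wall} and duality, the row of either resolvent at a site in the support of $\Theta$ has norm at most $\varkappa$ on the open sites at distance more than $w/3$. On all open sites it has norm at most $1$. Summing over $z$ and $z'$ gives \eqref{cut}.

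\subsection{Renormalization}
We assume from now on that $L\ge100\,r_{\max}$; the other case is treated in Section \ref{sec:end}. The \emph{wall} of a square $\Lambda$ of side $r$ is the set of its sites within distance $w$ of its complement. Consider the isolated system on $\Lambda$ in which exactly the wall is open, and define
\[
X(\Lambda)=r^{-2}\sum_{x,y}P_{xy}|x-y|^2\,.
\]
These variables are independent for disjoint squares.

\begin{lemma}\label{rg}
Let $\e_*>0$. If $K_0$ is large enough, depending only on $\e_*$, there is an $r\in[w^4,r_{\max}]$ such that $\E X(\Lambda)\le\e_*$ for all squares of side $r$.
\end{lemma}

\begin{proof}
Let $s(r)$ be the supremum of $(\E X(\Lambda)^2)^{1/2}$ over the squares of side $r$. Start from a square of side $r_0=w^4$ with all sites open. Its energy is at most $4\sigma r_0^2$ by \eqref{sigma}. Lemma \ref{energy}(iii) then gives $s(r_0)\le C\sigma$.

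Suppose that $r\ge r_0$ and $s(r)\le s$. Let $\sigma'=6s+2$ and $n=\lceil e^{C_\e\sigma'}\rceil$, with $C_\e\ge1$ as in Proposition \ref{core}, and suppose that $nr\le r_{\max}$. Divide a square $\Lambda$ of side $nr$ into $n^2$ squares $\Lambda_i$ of side $r$. Open all their walls, let $J$ be the wall of $\Lambda$, and measure lengths in units of $r$.

In the notation \eqref{hyp}, the edges shorter than $w$ sites contribute at most $Cw^3/r\le1$ to $Y_i$. Together with \eqref{cut} this gives $Y_i\le6X(\Lambda_i)+2$. Proposition \ref{core} therefore yields
\begin{equation}\label{step}
\E X(\Lambda)\le\e\sigma'\,.
\end{equation}
Moreover, we may apply Lemma \ref{energy}(iii) and use the independence of the $X(\Lambda_i)$. This shows that $X(\Lambda)\le\sigma'+X'$, where $\E X'^2\le C\sigma'^2/n^2+C\sigma'\le C\sigma'$. Multiplying by $X(\Lambda)$ and using \eqref{step}, we obtain
\[
s(nr)\le\sqrt\e\,\sigma'+C\sqrt{\sigma'}\,.
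\]
For $\e=24^{-2}$ the right-hand side is at most $s/2+C_1$.

By induction we find scales $r_k$ with $s(r_k)\le2^{-k}C\sigma+2C_1$ and $\log(r_{k+1}/r_k)\le C(2^{-k}\sigma+1)$. After $\lceil\log_2\sigma\rceil$ steps we have $s(r_k)\le C$ and $\log(r_k/r_0)\le C\sigma$. One more step, with $\e$ small in \eqref{step}, proves the claim. All scales used are at most $r_{\max}$ if $K_0$ is large.
\end{proof}

\subsection{Exponential decay}
The next estimate is a form of the weak-$L^1$ bound of \cite{AENSS}; a version on the disk also appears in \cite{OAI}. Its constant does not depend on the dimensions of the matrices. In this subsection $\|\cdot\|$ is the Hilbert--Schmidt norm.

\begin{lemma}\label{weak}
Let $\mathcal C$ be a contraction, and let $Z$ be diagonal with independent uniform phases. For deterministic matrices $U_1,U_2$ we have
\[
\E\|U_1Z(1-\mathcal CZ)^{-1}U_2\|^{1/2}\le C\|U_1\|^{1/2}\|U_2\|^{1/2}\,.
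\]
\end{lemma}

\begin{proof}
Replace $Z$ by $zZ$, with $z$ an independent uniform phase, and condition on $Z$. For a vector $u$, the function $z\mapsto\langle u,(1-z\mathcal CZ)^{-1}u\rangle$ has positive real part in the disk and equals $|u|^2$ at zero. By Kolmogorov's inequality its moment of order $1/2$ on the circle is at most $C|u|$. Polarization and homogeneity give
\[
\E_z|\langle u,(1-z\mathcal CZ)^{-1}v\rangle|^{1/2}\le C|u|^{1/2}|v|^{1/2}\,.
\]
Now use that $\|U\|^{1/2}\le C\,\E|\langle g,Ug'\rangle|^{1/2}$ for any matrix $U$ and independent standard Gaussian vectors $g,g'$.
\end{proof}

Fix $r$ as in Lemma \ref{rg}, and let $\Lambda_\rho(z)=\{x:|x-z|_\infty\le\rho\}$. We work on the whole torus. Write $S^O(U,U')$ for the block of $S^O$ between $O\cap U$ and $O\cap U'$. For $\rho\ge5r$ define
\[
\tau(\rho)=\max_{z,O}\,\E\bigl\|S^O\bigl(\Lambda_r(z),\Lambda_\rho(z)^c\bigr)\bigr\|^{1/2}\,.
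\]

\begin{lemma}\label{decay}
If $\e_*$ is a small enough absolute constant, then $\tau(\rho)\le Ce^{-\rho/(7r)}$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{init}
\tau(5r)\le C\e_*^{1/4}\,.
\end{equation}
The right-hand side of \eqref{close} is holomorphic in $Z$ and equals $S_{JJ}$ at $Z=0$. So closing a port increases the expectation of every remaining $P_{xy}$. As we shall bound the second moment of the block, we may therefore assume that $O\subset\Lambda_r(z)\cup\Lambda_{5r}(z)^c$.

Take a square of side $3r$ containing $\Lambda_r(z)$, and surround it by a ring of $16$ squares of side $r$. Let $f$ be $Cr^{-1}$-Lipschitz, equal to $0$ inside the ring and to $1$ outside it. The squared norm of our block is $Q(f)/2$. By Lemma \ref{energy}(i), its expectation does not decrease if we open the walls of the $16$ squares and all sites not in the ring. For that system, \eqref{cut} gives $\E Q(f)\le C\e_*+Cw^3/r+r_{\max}^{-100}\le C\e_*$, provided that $K_0$ is large. This proves \eqref{init}.

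Now let $\rho\ge12r$. Write $U=\Lambda_r(z)$ and $U'=\Lambda_\rho(z)^c$, and let $\cW=\{x:\bigl||x-z|_\infty-6r\bigr|\le w\}$. Set $S=S^{O\cup\cW}$. We close the ports of $\cW\setminus O$ using \eqref{close}. Lemma \ref{weak} gives
\begin{equation}\label{SL}
\E\|S^O(U,U')\|^{1/2}\le\E\|S(U,U')\|^{1/2}+C\,\E\bigl[\|S(U,\cW)\|^{1/2}\|S(\cW,U')\|^{1/2}\bigr]\,.
\end{equation}

Cut the torus along the boundary of $\Lambda_{6r}(z)$, and use $G=G^\oplus-G^\oplus\Theta G$ for the system in which $O\cup\cW$ is open. Applying \eqref{wall} to each column, we get
\[
\|S(U,U')\|\le\Delta\varkappa\|S(\cW,U')\|\,,\qquad\|(S-S^\oplus)(\cW,U'')\|\le\Delta\varkappa\|S(\cW,U'')\|
\]
for $U''=U$ and $U''=U'$. Thus the two norms in the last term of \eqref{SL} are within a factor $2$ of the corresponding norms for $S^\oplus$, and the latter are independent. So the expectation factorizes, up to a constant.

We have $\E\|S(U,\cW)\|^{1/2}\le\tau(5r)$. Covering $\cW$ by a bounded number of squares $\Lambda_r(z')$ with $z'\in\Lambda_{7r}(z)$, we also have $\E\|S(\cW,U')\|^{1/2}\le C\tau(\rho-7r)$. Hence
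\[
\tau(\rho)\le C\bigl((\Delta\varkappa)^{1/2}+\tau(5r)\bigr)\,\tau(\rho-7r)\,.
\]
By \eqref{init}, the prefactor is at most $e^{-1}$ if $\e_*$ is small and $K_0$ is large. Since $\tau$ is nonincreasing, the claim follows.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{evec}}\label{sec:end}
Let $x\ne y$ and $O=\{x,y\}$. The resolvent identity gives
\[
G_{xy}(E)=G^O_{xy}\,\frac{\det(1-Z)}{\det(1-ZS^O)}\,.
\]
As in Lemma \ref{weak}, we multiply $Z$ by a uniform phase $z$. The denominator becomes $(1-z\mu_1)(1-z\mu_2)$ with $|\mu_j|=1$, and its modulus has a bounded moment of order $-1/4$. Therefore
\[
\E|G_{xy}(E)|^{1/4}\le C\,\E|G^O_{xy}|^{1/4}\le C\,.
\]
The bound $\E|G_{xx}(E)|^{1/4}\le C$ follows by averaging over $V_x$. This proves Theorem \ref{main} if $|x-y|\le100\,r_{\max}$, and in particular if $L<100\,r_{\max}$. Otherwise $\E|G^O_{xy}|^{1/4}\le\tau(|x-y|_\infty-1)^{1/2}$, and we apply Lemma \ref{decay}. Since $r\le r_{\max}\le\Delta^Ce^{C\sigma}$, the theorem follows.

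The passage to eigenvectors is the standard rank-one argument; see \cite{AW}. The spectrum is almost surely simple. We have $G_{xx}(E)=(V_x-v(E))^{-1}$ and $G_{xy}(E)=\phi(E)G_{xx}(E)$, where $v$ and $\phi$ do not depend on $V_x$. The eigenvalues with $u_\alpha(x)\ne0$ are the solutions of $v(E)=V_x$. At such a solution $|u_\alpha(x)|^2=1/|v'(E)|$ and $u_\alpha(y)=\phi(E)u_\alpha(x)$.

Let $\varrho$ be the Cauchy density. A change of variables gives
\[
\E\sum_{\lambda_\alpha\in\mathcal I}|u_\alpha(x)|^{7/4}|u_\alpha(y)|^{1/4}=\int_{\mathcal I}\E\bigl[\varrho(v(E))|\phi(E)|^{1/4}\bigr]\dd E\le C\int_{\mathcal I}\E|G_{xy}(E)|^{1/4}\,\dd E\,.
\]
In the last step we used $\varrho(v)\le C\int\varrho(v')|v'-v|^{-1/4}\dd v'$. The same bound holds with $x$ and $y$ exchanged, and Cauchy--Schwarz gives \eqref{corr}.\qed

\appendix
\section{The classical conductivity}

In this appendix $\gamma$ is again general, and $G=(H_{0,\Lambda}-E-\ii\gamma)^{-1}$.

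\subsection{Proof of Corollary \ref{lloyd}}
Take $\Delta=4/\gamma$, and let $\Lambda$ have side $r\ge\Delta$. The eigenvalues of $H_{0,\Lambda}$ are $e(k)=2\cos k_1+2\cos k_2$, where $k_j\in\frac\pi{r+1}\{1,\dots,r\}$. The commutator $\mathcal J=[H_{0,\Lambda},F_1]$ satisfies $\mathcal J^*\mathcal J\le4\sin^2k_1$, where the right-hand side is viewed as an operator that is diagonal in the eigenbasis. Hence
\[
\|[G,F_1]\|_{\rm HS}^2=\|G\mathcal JG\|_{\rm HS}^2\le\tr\bigl(\mathcal J^*\mathcal J|G|^4\bigr)\le\sum_k\frac{4\sin^2k_1}{((e(k)-E)^2+\gamma^2)^2}\,.
\]
The sum of $\sin^2k_1$ over those $k_1$ for which $2\cos k_1$ lies in a given interval of length $\gamma$ is at most $Cr\gamma$. So the right-hand side is at most $Cr^2\gamma^{-3}$. Thus $\sigma(E)\le C/\gamma$ for all $E$, and Corollary \ref{evec} applies.\qed

\subsection{Proof of Corollary \ref{rbm}}
Take $\Delta=L^{\e'}$, with $\e'$ so small that the prefactor in Theorem \ref{main} is at most $L^\e$. By the moment assumption, with probability at least $1-L^{-D-1}$ the condition \eqref{range} holds and the maximum in \eqref{crude} is at most $2W^2/\gamma^2$. This proves the last claim, and also the first claim when $W$ is bounded. It remains to prove that $\sigma(E)\le CW^2$ for large $W$ and $|E|\le2-\kappa$.

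Let $\ell=\lfloor W^{6/5}\rfloor$. For $x\in\T$, let $H^x$ be a random band matrix on a torus of side $\ell$ centred at $x$. It shares the entries of $H_0$ within distance $\ell/3$ of $x$, and its other entries are chosen independently. Let $G^x$ be its resolvent at $E+\ii\gamma$, and set $T_{uv}=\sum_is_{ui}|G^x_{iv}|^2$.

We use \cite[Lemmas 3.4 and 3.5, Theorem 4.1]{EKYY}. For any $\delta,D'>0$ and large $W$, these results state that with probability at least $1-W^{-D'}$
\[
T=|m|^2sT+|m|^2s+\mathcal E\,,\qquad\max_{u,v}|\mathcal E_{uv}|\le W^\delta\bigl(W^{-4}\gamma^{-2}+W^{-3}\gamma^{-1}\bigr)\,.
\]
Here $m$ is the Stieltjes transform of the semicircle law, and $1-|m|^2\asymp\gamma$. We solve for $T$ by a geometric series. Since $j$ steps of the walk $s$ have mean square displacement at most $jW^2$, we get
\begin{equation}\label{localW}
\gamma^2\sum_y|x-y|^2|G^x_{xy}|^2\le CW^2+C\gamma\ell^4\max|\mathcal E_{uv}|\le CW^2\,.
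\end{equation}
Truncation and the matrix Bernstein inequality \cite{Tro} show that $\|H^x\|\le W^{1/100}$ with the same probability.

Let $\chi_x=0$ if this norm bound and \eqref{localW} both hold and $x$ is at distance at least $\ell$ from the boundary of $\Lambda$. Otherwise let $\chi_x=1$. If $\chi_x=0$, the Combes--Thomas estimate shows that $G^xe_x$ decays exponentially on the scale $W^{1.11}\ll\ell$. The resolvent identity then shows that $Ge_x$ differs by at most $W^{-100}$ in norm from the restriction of $G^xe_x$ to $|y-x|\le\ell/8$. So for every $x\in\Lambda$,
\[
\gamma^2\sum_{|y-x|\le\ell}|x-y|^2|G_{xy}|^2\le CW^2+\ell^2\chi_x\,,\qquad\sum_{|y-x|\ge\ell/4}|G_{xy}|^2\le W^{-200}+\gamma^{-2}\chi_x\,.
\]

For the distant points let $F(y)=(|y-x|-\ell/2)_+$, so that $FGe_x=G[H_0,F]Ge_x$. With $b_u=\sum_{v,v'}|h_{uv}||h_{vv'}|$, Cauchy--Schwarz gives
\[
\gamma^2\sum_{|y-x|>\ell}|x-y|^2|G_{xy}|^2\le4\|[H_0,F]Ge_x\|^2\le4W^2\sum_{|u-x|\ge\ell/4}b_u|G_{ux}|^2\,.
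\]
Summing over $x$, we see that the left-hand side of \eqref{sigma} is at most
\[
\sum_{u\in\Lambda}\Bigl(CW^2+\ell^2\chi_u+4W^2b_u\bigl(W^{-200}+\gamma^{-2}\chi_u\bigr)\Bigr)\,.
\]
The summands have $L^p$ norms at most $C_pW^{10}$, and they are independent at distances greater than $2\ell$. Away from the boundary their means are at most $CW^2$. The side of $\Lambda$ is at least $L^{\e'}$, and $W\le\log L$. A high moment bound therefore shows that the sum is at most $CW^2|\Lambda|$, except with a probability smaller than any power of $L$.

Finally, we take a union bound over all squares and over a grid of energies of spacing $L^{-10}$. This suffices, because the left-hand side of \eqref{sigma} is $L^6$-Lipschitz in $E$.\qed

\end{document}
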